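\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{latexsym}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}{Lemma}[section]

\begin{document}

\title{Reflection Groups over Finite Fields and Hyperbolic Manifolds with One Cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Long and Reid raised the question whether a hyperbolic manifold of finite volume and dimension $n \geq 4$ can have just one cusp. Kolpakov and Martelli found examples for $n=4$. We construct infinitely many orientable arithmetic examples, with toral cusp, in each dimension from $5$ to $10$. The problem is reduced to an intersection property for a finite quotient of a crystallographic reflection group. For $n=5$ or $6$, reduction modulo $3$ has this property; for larger $n$, a finite extension of the reduced group does.
\end{abstract}

\section{Introduction}
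\label{intro}

A non-compact complete hyperbolic manifold of finite volume has finitely many ends, or \textit{cusps}. Passing to a cover easily makes their number large, but it is hard to keep the number small.

Manifolds with one cusp abound in dimensions $2$ and $3$. In their work on flat manifolds as cusp cross-sections, Long and Reid \cite{lr1,lr2} raised the question of their existence in higher dimensions. Kolpakov and Martelli \cite{km} gave the first examples in dimension $4$, and others followed in \cite{ks,rt2}. Ratcliffe and Tschantz \cite{rt1} found a $5$-manifold with two cusps. To our knowledge, no manifold with one cusp has been found in any dimension $n \geq 5$. More is known for orbifolds: Stover \cite{sto} gave arithmetic orbifolds with one cusp up to dimension $11$, and proved that there are none for $n \geq 30$. The difficulty is to remove the torsion without multiplying the cusp.

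Our approach comes from abstract polytopes. Monson and Schulte \cite{ms} reduce a crystallographic Coxeter group modulo an odd prime, and ask whether the resulting finite group retains the \textit{intersection property} for its standard subgroups. They trap the intersection of two such subgroups in the pointwise stabilizer of a plane in a finite orthogonal space, and then examine that stabilizer. We shall see that the same property, for two subgroups which share a Euclidean subgroup, allows one to join many cusps into one.

\begin{THM}
\label{main}
For each $n$ with $5 \leq n \leq 10$, there are infinitely many orientable arithmetic hyperbolic $n$-manifolds of finite volume which have exactly one cusp. The cross-section of the cusp is a flat torus.
\end{THM}

In Section~\ref{notation} we describe one reflection group in each of these dimensions. In Section~\ref{interprop} we show that a finite quotient with the intersection property yields the required manifolds. Such quotients are found in Section~\ref{modthree} for $n=5,6$, by an elementary calculation modulo $3$, and in Section~\ref{higher} for the remaining dimensions, with the help of known theorems on Dehn filling. The question remains open for $n \geq 11$.

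\section{Notation}
\label{notation}

For each $n$ we take the following root system $X$ in $\mathbb{R}^{n-2}$, scaled so that its highest root $\theta$ has $\theta^2 = 2$:
\[
\begin{array}{c|cccccc}
n & 5 & 6 & 7 & 8 & 9 & 10 \\ \hline
X & A_3 & F_4 & D_5 & E_6 & E_7 & E_8 \\
\mu & 1 & 1 & 5/4 & 4/3 & 3/2 & 1
\end{array}
\]
Let $b_1, \ldots, b_{n-2}$ be the simple roots, $F$ the Weyl group, and $Q$ the lattice spanned by the orbit $F\theta$. The reflections in the walls of the alcove
\[ \mathcal{A} = \{ x \mid b_i \cdot x \geq 0 \mbox{ for all } i, \;\; \theta \cdot x \leq 1 \} \]
generate the Euclidean Coxeter group $P = Q \rtimes F$, with diagram $\widetilde{X}$. The number $\mu$ in the table is the maximum of $x^2$ on $\mathcal{A}$, that is, the squared covering radius of $Q$ (see \cite[Ch.~4]{cs}).

We use coordinates $(x,y,h) \in \mathbb{R}^{n-2} \times \mathbb{R} \times \mathbb{R}_{>0}$ in the upper half-space $\mathbb{H}^n$, and let $P$ act on $x$ alone. Let $s$ be the reflection in the hyperplane $y=0$, and $u$ the reflection in the hemisphere $x^2+y^2+h^2=2$. This hemisphere meets the wall $\theta \cdot x = 1$ at the angle $\pi/3$. It is orthogonal to the other walls of $\mathcal{A}$, and to $y=0$.

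Suppose first that $X \neq E_7$. Put $y_0 = 1/\sqrt{2}$, and let $\Pi$ be the polyhedron
\begin{equation}
\label{poly}
x \in \mathcal{A}, \qquad 0 \leq y \leq y_0, \qquad x^2+y^2+h^2 \geq 2 .
\end{equation}
Let $t$ be the reflection in $y = y_0$. Then $\Pi$ is a Coxeter polyhedron with diagram
\[ \widetilde{X}\;\frac{}{\;\;\;\;\;\;\;}\!
\stackrel{u}{\bullet}\!\frac{}{\;\;\;\;\;\;\;}\!
\stackrel{t}{\bullet}\!\frac{\infty}{\;\;\;\;\;\;\;}\!
\stackrel{s}{\bullet} \;, \]
where $u$ is joined to the extending node of $\widetilde{X}$. Since $\mu + y_0^2 < 2$, it has finite volume, and $\infty$ is its only ideal vertex.

When $X = E_7$, the alcove has a second special vertex $\omega$, with $\omega^2 = 3/2$, and an involutory symmetry $\sigma$ which interchanges $0$ and $\omega$. Now put $y_0 = \sqrt{5/2}$, and define $\Pi$ by (\ref{poly}) together with
\[ (x-\omega)^2 + (y-y_0)^2 + h^2 \geq 2 . \]
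The two hemispheres are orthogonal, and each misses the opposite wall $y=y_0$ or $y=0$. So $\Pi$ is again a Coxeter polyhedron. The other vertices of $\mathcal{A}$ lie within distance $1$ of both $0$ and $\omega$. Hence the concave function $\sqrt{2-x^2} + \sqrt{2-(x-\omega)^2}$ is at least $2$ at every vertex of $\mathcal{A}$, and exceeds $y_0$ throughout $\mathcal{A}$. Thus $\Pi$ again has finite volume and only one ideal vertex. In this case we let $t$ be the symmetry $(x,y,h) \mapsto (\sigma x, y_0 - y, h)$ of $\Pi$.

Polyhedra of these kinds are familiar from \cite{max,tum}. In all cases we put
\[ C = \langle P,u \rangle, \qquad G = \langle C,t \rangle, \qquad \Gamma = \langle G,s \rangle . \]
So $\Gamma$ is the reflection group of $\Pi$, extended by $t$ if $X=E_7$. The Coxeter presentation gives
\begin{equation}
\label{amalg}
\Gamma = G *_C (C \times \langle s \rangle) .
\end{equation}
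The orbifold $\Gamma \backslash \mathbb{H}^n$ has one cusp, with group $\Gamma_\infty = \langle P,s,t \rangle$. Here $P$ is normal, and $\Gamma_\infty / P$ is the infinite dihedral group generated by $s$ and $t$. The linear parts of $\Gamma_\infty$, acting on $\mathbb{R}^{n-2}$, form the group $F$. (For $E_7$, recall that $F$ is the full automorphism group of the root system.)

The facet $y=0$ of $\Pi$ is orthogonal to every facet which it meets. Therefore the union $D$ of the $G$-images of $\Pi$ is a convex region, bounded by the $G$-images of the hyperplane $y=0$, and these are pairwise disjoint. The stabilizer in $G$ of that hyperplane is $C$. The orbifold $C \backslash \mathbb{H}^{n-1}$ also has one cusp, with group $P$.

Each group $\Gamma$ preserves a lattice $L$ of signature $(n,1)$. For $X \neq E_7$ take
\[ L = Q \perp \langle \delta, \delta' \rangle \perp \langle v \rangle, \qquad
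\delta^2 = \delta'^2 = 0, \quad \delta \cdot \delta' = -1, \quad v^2 = 2 . \]
The facets of $\Pi$ have roots $b_1, \ldots, b_{n-2}$ and
\[ b_0 = \delta - \theta, \quad b_u = \delta' - \delta, \quad b_t = \delta - v, \quad b_s = v . \]
For $X=E_7$, let $L$ have as basis the roots $b_0, \ldots, b_7, b_u, t(b_u)$ of norm $2$, and let $\delta$ be the null root of $\widetilde{E}_7$. The diagram of this basis is $\widetilde{E}_7$ with a node added at each end, and its determinant is $-5$. The vector $w$ dual to $t(b_u)$ has $w^2 = 2/5$ and $5w \in L$, so that $s(z) = z - 5(z \cdot w)w$ preserves $L$. Thus $\Gamma$ always has finite index in $O(L)$, and is arithmetic.

A superscript $3$ denotes the image of a group in $O(L/3L)$, and $\Gamma(3)$ is the kernel of $\Gamma \rightarrow \Gamma^3$. The elements of $\Gamma(3)$ have determinant $1$, and so preserve orientation. By Minkowski's lemma, $\Gamma(3)$ is torsion-free. The same lemma, applied to the definite lattice $(L \cap \delta^\perp)/\langle \delta \rangle$, shows that $\Gamma(3) \cap \Gamma_\infty$ consists of translations.

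\section{The Intersection Property}
\label{interprop}

Let $N$ be a normal subgroup of finite index in $G$, contained in $\Gamma(3)$, and let bars denote images in $G/N$. We say that $G/N$ has the \textit{intersection property} if
\begin{equation}
\label{inter}
\overline{C} \cap \overline{tCt} = \overline{P} .
\end{equation}
For $X=E_7$, the subgroups $C$ and $tCt$ arise by deleting one or the other end node of the diagram, and $P$ by deleting both, just as in \cite{ms}. Throughout this section we assume (\ref{inter}).

The quotient $Y = N \backslash D$ is an orientable hyperbolic manifold of finite volume, with totally geodesic boundary. We call its boundary components \textit{ports}. They correspond to the cosets $g\overline{C}$, and each is a copy of the same regular cover of $C \backslash \mathbb{H}^{n-1}$, with deck group $\overline{C}$. An \textit{isomorphism} of ports will mean an isomorphism of these covers. Since $C$ contains reflections, there are isomorphisms between any two ports which preserve orientation, and others which reverse it.

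The cusps of the port $g\overline{C}$ correspond to the cosets $gc\overline{P}$, with $c \in \overline{C}$. There are at least two of them, because $P$ fixes $\delta$, while $u(\delta) = \delta + b_u \not\equiv \delta \pmod{3}$. By (\ref{inter}) it follows that $\overline{t} \notin \overline{C}$, so that $N \cap \langle P,t \rangle = N \cap P$ is a group of translations. Each cusp of $Y$ therefore has cross-section
\begin{equation}
\label{slab}
\mbox{(flat $(n-2)$-torus)} \times \mbox{(closed interval)} .
\end{equation}
The cusp $gc\overline{P}$ runs from the port $g\overline{C}$ to the different port $gc\overline{t}\,\overline{C}$. Now (\ref{inter}) says precisely that \textit{no two cusps join the same pair of ports}.

Take finitely many copies of $Y$, each with either orientation, and glue some pairs of distinct ports by orientation-reversing isomorphisms. If all ports are used, the result is an oriented manifold which finitely covers the orbifold $\Gamma \backslash \mathbb{H}^n$. Its cusps are closed chains of the pieces (\ref{slab}). This way of chaining cusps is due, for $n=4$, to Kolpakov and Martelli \cite{km}. If instead some ports remain free, and no chain closes up, we call the result a \textit{block}. Blocks need not be connected. The \textit{graph} of a block has the free ports as vertices and the cusps as edges. It is regular, of valency at least $2$. We have just seen that the graph of $Y$ is simple.

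\begin{LEM}
\label{bip}
There is a block whose graph is simple and bipartite.
\end{LEM}

\noindent
\textbf{Proof.}
Let $Z$ be a block whose graph is simple and has a proper colouring $\chi$ with $k \geq 3$ colours. It suffices to produce another with $k-1$ colours. Let $B$ be one colour class, and identify the remaining colours with $\mathbb{Z}_{k-1}$. Take a copy $Z_J$ of $Z$ for each subset $J \subseteq B$, with the orientation reversed when $|J|$ is odd. Whenever $J$ and $J'$ differ in just one element $b$, glue the ports $b$ of $Z_J$ and $Z_{J'}$ by the identity.

No edge has both ends in $B$, so no chain closes up. The new graph has the vertices $(p,J)$ with $p \notin B$. An old edge $pp'$ which avoids $B$ gives edges from $(p,J)$ to $(p',J)$. An old edge $pb$ with $b \in B$ gives edges from $(p,J)$ to $(p,J')$, where $J$ and $J'$ differ in $b$. This graph is simple. We colour it properly by giving $(p,J)$ the colour $\chi(p)$ for $|J|$ even, and $\chi(p)+1$ for $|J|$ odd.
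\hfill $\square$

\medskip
From now on, let $Z$ be the disjoint union of such a block and its mirror image, that is, a copy with the opposite orientation. Divide the free ports into \textit{left} and \textit{right} ones according to the bipartition, in the same way in both halves. Let $E$ be the set of cusps of $Z$.

In order to control the cross-section of the final cusp, we keep track of frames. A cusp $e \in E$ has local charts in $\mathbb{H}^n$ which place it at $\infty$ and are compatible with the projection to $\Gamma \backslash \mathbb{H}^n$. Any two differ by an element of $\Gamma_\infty$. Pulling back the standard basis of $\mathbb{R}^{n-2}$ by such a chart gives a basis of parallel vector fields on the torus in (\ref{slab}), which we call a \textit{frame} at $e$. The group $F$ acts simply transitively, on the right, on the frames at $e$. A frame is \textit{positive} if, followed by the direction from left to right and the direction towards $\infty$, it gives the orientation of $Z$. Let $\Phi$ be the set of all frames at all cusps of $Z$.

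The union of the left ports has a group of orientation-preserving automorphisms, which permute the ports by isomorphisms. So has the union of the right ports. Both groups act on $\Phi$, preserving positivity and commuting with $F$. Let $K$ be the permutation group on $\Phi$ which they generate. For a free port $p$, let $K_p \leq K$ consist of the orientation-preserving deck transformations of $p$, extended by the identity. Since $\overline{C}$ is transitive on the cusps of $p$, and $P$ maps onto $F$, the group $K_p$ is transitive on the positive frames at the cusps of $p$.

\begin{LEM}
\label{alt}
Choose a positive frame $\varphi_e$ at each cusp $e \in E$. Then, for every even permutation $\pi$ of $E$, the group $K$ contains the map
\[ \varphi_e f \longmapsto \varphi_{\pi(e)} f \qquad (e \in E, \; f \in F) . \]
\end{LEM}

\noindent
\textbf{Proof.}
Call this map the lift of $\pi$. Call a triple of cusps \textit{good} if the lifts of the $3$-cycles on it lie in $K$, for every choice of positive frames. The set of good triples is $K$-invariant, and we must show that every triple is good.

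Let $e$ join the ports $p$ and $q$, let $e' \neq e$ be a cusp at $p$, and let $e'' \neq e$ be a cusp at $q$. Choose $a \in K_p$ and $b \in K_q$ with $a(\varphi_e) = \varphi_{e'}$ and $b(\varphi_e) = \varphi_{e''}$. Let $\tau$ be the lift of the transposition $(e\;e')$. As the graph is simple, $e$ is the only cusp common to $p$ and $q$. Hence $a$ and $\tau$ agree on all frames at cusps of $q$, and so on the support of $b$. It follows that
\[ aba^{-1}b^{-1} = \tau \cdot b \tau b^{-1} . \]
Now $b$ fixes $\varphi_{e'}$, so $b \tau b^{-1}$ is the lift of $(e''\;e')$. Thus $\{e,e',e''\}$ is good.

Next consider the action of $K$ on $E$, and the normal subgroup generated by all the $3$-cycles in it. By what we have shown, each orbit of this subgroup is a union of edge sets of components of the graph. Each component has at least two left ports. If there were two orbits, we could interchange a left port of one with a left port of the other, fixing all remaining left ports. This element of $K$ would not permute the orbits, contrary to normality. So there is just one orbit. A transitive group generated by $3$-cycles is the alternating group. Hence $K$ is transitive on triples, and all triples are good.
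\hfill $\square$

\begin{THM}
\label{crit}
Suppose that $G/N$ has the intersection property. Then $\Gamma \backslash \mathbb{H}^n$ has orientable manifold covers, of arbitrarily large finite degree, which have exactly one cusp. The cross-section of this cusp is a torus.
\end{THM}

\noindent
\textbf{Proof.}
Let $\iota$ be the involution of $Z$ which interchanges its two halves by the identity. It reverses orientation, and takes positive frames to negative ones. Fix a reflection $j \in F$. We can choose the positive frames $\varphi_e$ so that
\begin{equation}
\label{mirror}
\iota(\varphi_e) = \varphi_{\iota(e)}\, j \qquad (e \in E) .
\end{equation}
On $E$, the involution $\iota$ is a perfect matching. The alternating group is transitive on perfect matchings, since each of them is preserved by a transposition. So there is an even permutation $\pi$ for which the matchings $\iota$ and $\pi^{-1} \iota \pi$ together form a single cycle. Let $g \in K$ be its lift, as in Lemma~\ref{alt}. Write
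\[ g = g_{2m} \cdots g_2 g_1 , \]
where $g_i$ comes from an automorphism of the right ports for $i$ odd, and of the left ports for $i$ even. By inserting identities we may make $m$ as large as we please.

Take copies $Z_0, \ldots, Z_{2m}$ of $Z$, with alternating orientations. Glue $Z_{i-1}$ to $Z_i$ by $g_i$, along their right ports for $i$ odd, and along their left ports for $i$ even. The left ports of $Z_0$ and the right ports of $Z_{2m}$ are still free; in each of these two copies, glue them in pairs by $\iota$. We obtain an oriented manifold $M$ without boundary, which covers $\Gamma \backslash \mathbb{H}^n$.

Every chain of cusps meets $Z_0$. Follow one from $Z_0$ to $Z_{2m}$ and back, and then across the left ports of $Z_0$. Frames are transported by $\iota g^{-1} \iota g$. The cusps of $M$ thus correspond to the cycles formed by the matchings $\iota$ and $\pi^{-1} \iota \pi$, so there is just one. Since every component of $M$ has a cusp, $M$ is connected.

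Finally, by (\ref{mirror}) and $j^2=1$, the map $\iota g^{-1} \iota g$ permutes the chosen frames $\varphi_e$ among themselves. So when the chain closes up, $\varphi_e$ returns to itself. The cross-section of the cusp is therefore a closed flat manifold with trivial holonomy, that is, a torus.
\hfill $\square$

\medskip
\noindent
\textbf{Remark}. If (\ref{inter}) fails, the cosets of $\overline{C} \cap \overline{tCt}$ gather the cusps into bundles which run in parallel from port to port. Every isomorphism of ports respects these bundles, so that Lemma~\ref{alt} is no longer available.

\section{The groups with $n=5$ or $6$}
\label{modthree}

In the two lowest dimensions we can take $N = G \cap \Gamma(3)$, so that $G/N$ is the modular reflection group $G^3$. For $n=6$, $G$ is the crystallographic string Coxeter group $[3,4,3,3,3,3]$. The proof follows the method of \cite[Thm.~3.3]{ms} for a singular middle section.

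\begin{THM}
\label{small}
If $X = A_3$ or $F_4$, then $G^3$ has the intersection property.
\end{THM}

\noindent
\textbf{Proof.}
Here $Q$ is the lattice $D_3$ or $D_4$ of integer vectors with even sum. So $Q/3Q = \mathbb{Z}_3^{\,n-2}$ with the standard form, and $L/3L$ is non-singular.

Let $g \in C^3 \cap (tCt)^3$. The group $C$ fixes $v$, and $tCt$ fixes $t(v) = 2\delta - v$. Hence $g$ fixes the plane $\langle v, \delta \rangle$ pointwise. The pointwise stabilizer of this plane in $O(L/3L)$ is
\[ (Q/3Q) \rtimes O(Q/3Q) , \]
where an element $a$ of the first factor acts on $Q/3Q$ by $x \mapsto x + (x \cdot a)\delta$. The translations in $P$ reduce onto the first factor. Multiplying $g$ by one of them, we may assume that $g \in O(Q/3Q) \cap C^3$. It remains to show that $g \in F$. (By Minkowski's lemma, $F$ embeds in $O(Q/3Q)$.)

If $X = F_4$, then $O(Q/3Q) = O(4,3,+1)$ has order $1152$, and so equals $F$.

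If $X=A_3$, the only vectors of norm $1$ in $\mathbb{Z}_3^{\,3}$ are the $\pm e_i$. So $O(Q/3Q)$ consists of the $48$ signed permutations. Its subgroup $F$ has index $2$, and does not contain the reflection with root $e_1$. Normalize the spinor norm so that a reflection with root $a$ has the value $a^2/2$, modulo squares. It is then trivial on $C^3$, which is generated by reflections with roots of norm $2$. But it is non-trivial on the reflection with root $e_1$. Hence $g \in F$.
\hfill $\square$

\medskip
Together with Theorem~\ref{crit}, this proves Theorem~\ref{main} for $n=5$ and $6$.

\section{The groups with $7 \leq n \leq 10$}
\label{higher}

For the remaining root systems, $O(Q/3Q)$ is too large compared with $F$ for the last argument to work. We look instead for a smaller subgroup $N$ of $G \cap \Gamma(3)$.

A group is \textit{compact special} if it is the fundamental group of a compact cube complex with a local isometry to the Salvetti complex of a right-angled Artin group \cite{hw1}. Virtually compact special groups are residually finite. If such a group is word-hyperbolic, its quasiconvex subgroups are also virtually compact special \cite[Cor.~7.8]{hw1}.

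Let $\Lambda$ be a finitely generated group, hyperbolic relative to subgroups $\Lambda_1, \ldots, \Lambda_k$. These subgroups form an almost malnormal family. Conversely, a word-hyperbolic group is hyperbolic relative to any finite, almost malnormal family of quasiconvex subgroups \cite[Thm.~7.11]{bow}. Given normal subgroups $N_i$ of $\Lambda_i$, the \textit{filling} along the $N_i$ is the quotient of $\Lambda$ by their normal closure. We use the following two results.

\begin{itemize}
\item[(F1)] There is a finite subset of $\Lambda \setminus \{1\}$ such that, if the $N_i$ avoid it, then the groups $\Lambda_i/N_i$ embed in the filling, and the filling is hyperbolic relative to them (Osin \cite[Thm.~1.1]{osin}).
\item[(F2)] Suppose that $\Lambda$ is virtually compact special. There are subgroups $\Lambda_i^\circ$ of finite index in $\Lambda_i$ such that, if $N_i \leq \Lambda_i^\circ$ and $\Lambda_i/N_i$ is finite or virtually cyclic for each $i$, then the filling is word-hyperbolic and virtually compact special (Einstein \cite[Thm.~2]{ein}). The cases needed here, with $\Lambda$ word-hyperbolic or the $\Lambda_i$ abelian, go back to Wise \cite{wise}.
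\end{itemize}

\noindent
{\bf 5.1.\ Filling the cusp}

We regard $Q$ as the translation subgroup of $P$. Each $mQ$ is normal in $\Gamma_\infty$, with virtually cyclic quotient. Let $\Gamma_1$ be the filling of $\Gamma$ along $mQ$. We cannot apply (F2) directly, because the natural cube complex for $\Gamma$ is not cocompact. So we first close up its ends, a device also found in \cite[Ch.~7]{wise}.

\begin{LEM}
\label{fill}
If $m$ is sufficiently divisible, then $\Gamma_1$ is word-hyperbolic and virtually compact special.
\end{LEM}

\noindent
\textbf{Proof.}
Let $W$ be the reflection group of $\Pi$, and $\mathcal{C}$ its Niblo--Reeves cube complex \cite{nr}. A vertex of $\mathcal{C}$ chooses a side of each mirror of $W$, so that any two chosen sides meet and all but finitely many contain $\Pi$. Adjacent vertices differ at one mirror. The complex is CAT(0), locally finite and finite-dimensional, and $W$ acts properly on it. Its maximal cubes correspond bijectively to the maximal families of pairwise intersecting mirrors. By Haglund and Wise \cite{hw2}, $W$ has a subgroup $H$ of finite index for which $H \backslash \mathcal{C}$ has a local isometry to a Salvetti complex $\mathcal{S}$. We may take $H$ to be normal in $\Gamma$ and contained in $\Gamma(3)$.

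Let $\xi$ be a parabolic point, and $T \cong \mathbb{Z}^{n-1}$ its stabilizer in $H$. The mirrors through $\xi$ fall into $d$ parallel classes, say. Consider the vertices which choose the side containing $\xi$ for every other mirror. They span a convex subcomplex $\mathcal{C}_\xi$, which is the standard cubical tessellation of $\mathbb{R}^d$, with $T$ acting by translations. Call a vertex of $\mathcal{C}_\xi$ \textit{deep} if all its neighbours lie in $\mathcal{C}_\xi$. We need three facts.

(i) \textit{The vertices of $\mathcal{C}_\xi$ which are not deep form finitely many $T$-orbits.} Take $\xi = \infty$. Such a vertex has a neighbour which chooses the inside of a hemispherical mirror. This mirror has radius at most $\sqrt{2}$ and centre $c$, say. For every vertical mirror at distance more than $\sqrt{2}$ from $c$, the vertex must then choose the side containing $c$. The claim follows, since $T$ acts cocompactly on $\mathbb{R}^{n-1}$.

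(ii) \textit{A deep vertex of $\mathcal{C}_\xi$ lies in no other $\mathcal{C}_{\eta}$.} Indeed, two of the edges at a vertex of $\mathcal{C}_\eta$ belong to mirrors which are tangent at $\eta$. If both pass through $\xi$, then $\xi = \eta$.

(iii) \textit{Only finitely many $H$-orbits of maximal cubes lie in no $\mathcal{C}_\xi$.} The mirrors of a maximal cube have roots in $L$ of norm $2$ or $10$. They are bounded in number and intersect pairwise, so only finitely many Gram matrices occur. A non-singular lattice has finitely many embeddings in $L$, up to $O(L)$ \cite[Satz~30.2]{kne}. Hence the families with non-singular span form finitely many $H$-orbits. If the span is singular, its radical is a rational isotropic line, that is, a parabolic point $\xi$ lying on all the mirrors. The cube then lies in $\mathcal{C}_\xi$.

It follows that $H \backslash \mathcal{C}$ is obtained from a compact space by attaching one cylinder $T \backslash \mathbb{R}^d$ for each cusp of $H$. The cylinder is the product of a torus with $\mathbb{R}^{d-n+1}$. It is attached along a tube, the product of that torus with a closed ball, which we take large enough to contain every cube having a vertex that is not deep.

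Choose $T' \leq \mathbb{Z}^d$ of rank $d-n+1$, with $T \cap T' = 0$. After replacing $T'$ by a multiple, we may assume that the tube embeds in the torus $(T \oplus T') \backslash \mathbb{R}^d$. We may also assume that the map $\mathbb{R}^d \rightarrow \mathcal{S}$ is $T'$-invariant. For this map is determined by the oriented edges of $\mathcal{S}$ assigned to the mirrors through $\xi$, and by $T$-invariance these recur periodically in each parallel class.

Now attach the tori in place of the cylinders. We obtain a compact cube complex with a map to $\mathcal{S}$. Near each vertex this map agrees with the old one near some vertex of $H \backslash \mathcal{C}$, so it is a local isometry. Its fundamental group $H^+$ is therefore compact special. By van Kampen's theorem, $H^+$ arises from $H$ by amalgamating $T_i \oplus T_i'$ along $T_i$, for each cusp $i$ of $H$. Hence $H^+$ is hyperbolic relative to the groups $T_i \oplus T_i'$ \cite[Thm.~0.1]{dah}.

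Let $Q_i$ be the conjugate of $Q$ at the cusp $i$. For sufficiently divisible $m$ we have $mQ_i \leq T_i$, and by (F2) the filling of $H^+$ along the subgroups $mQ_i \oplus mT_i'$ is word-hyperbolic and virtually compact special. Killing the $T_i'$ retracts it onto the filling of $H$ along the $mQ_i$. A retract of a word-hyperbolic group is quasiconvex, so this last group is also word-hyperbolic and virtually compact special. It has finite index in $\Gamma_1$.
\hfill $\square$

\medskip
\noindent
{\bf 5.2.\ Filling the boundary}

A second filling will make the image of $C$ finite, while leaving the cusp group alone. The reflection $s$ then forces the intersection property.

\begin{THM}
\label{large}
If $X = D_5$, $E_6$, $E_7$ or $E_8$, then $G$ has a normal subgroup $N \leq \Gamma(3)$ of finite index such that $G/N$ has the intersection property.
\end{THM}

\noindent
\textbf{Proof.}
Choose $m$ so that $mQ \leq \Gamma(3)$, and so that both Lemma~\ref{fill} and (F1) apply. Then reduction modulo $3$ factors through $\Gamma_1$, and $R = \Gamma_\infty / mQ$ is an almost malnormal subgroup of $\Gamma_1$. The element $z = s \cdot tst$ generates an infinite cyclic subgroup of finite index in $R$. In particular, $R$ is quasiconvex.

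Let $G_1$ be the quotient of $G$ by the normal closure of $mQ$, and let $C_1$ be the image of $C$ in it. From (\ref{amalg}) we have
\[ \Gamma_1 = G_1 *_{C_1} S, \qquad S = C_1 \times \langle s \rangle . \]
In the Bass--Serre tree, the vertex with stabilizer $S$ has valency $2$, and $s$ interchanges its two edges. So $s$ fixes only this vertex. Thus $S$ is the centralizer of $s$, and is quasiconvex \cite[III.$\Gamma$.3.9]{bh}. Moreover, for $g \notin S$, the product $s \cdot gsg^{-1}$ acts on the tree as a translation. This applies to $z$: we have $t \notin C_1$, since modulo $3$ the group $C$ preserves the span of its own roots, while $t$ does not.

For $g \notin S$, the group $S \cap gSg^{-1}$ centralizes $s \cdot gsg^{-1}$. In a word-hyperbolic group, an element of infinite order generates a subgroup of finite index in its centralizer. As $S$ contains no translations of the tree, $S \cap gSg^{-1}$ is finite. For the same reason, $S$ meets each conjugate of $R$ in a finite group. Hence $\Gamma_1$ is hyperbolic relative to $S$ and $R$.

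Let $\Gamma_2$ be the filling of $\Gamma_1$ along the trivial subgroup of $R$ and a normal subgroup of finite index in $S$. Since $S$ is residually finite, we can choose the latter to be trivial modulo $3$, and so that (F1) and (F2) apply. Then $\Gamma_2$ is residually finite, $R$ embeds in it as an almost malnormal subgroup, and the image $C_2$ of $C$ is finite.

Suppose that $g \in C_2 \cap tC_2t$. Then $g$ commutes with $s$ and $tst$, and hence with $z$. By almost malnormality, $g \in R$. But no non-trivial element of the infinite dihedral group $\Gamma_\infty/P$ commutes with both $s$ and $tst$. So $g$ lies in the image of $P$.

Finally, choose a finite quotient of $\Gamma_2$ which maps onto $\Gamma^3$ and is injective on the finite set $C_2 \cup tC_2t$. Let $N$ be the kernel of the resulting homomorphism on $G$. Then $N \leq \Gamma(3)$, and (\ref{inter}) holds.
\hfill $\square$

\medskip
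Theorems~\ref{crit} and \ref{large} now complete the proof of Theorem~\ref{main}.

The construction depends on an invariant family of disjoint hyperplanes which passes through the only cusp. In dimension $10$ such a family exists because the lattice $E_8$ has so small a covering radius. We know of no such family in dimension $11$, and by Stover's theorem any examples with $n \geq 30$ would have to be non-arithmetic.

\end{document}
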